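\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[top=3cm,bottom=2.5cm,left=2cm,right=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{On the free boundary of the nonlinear Signorini problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known sharp bounds on the size of the free boundary in thin obstacle problems rely on the monotonicity of Almgren's frequency, for which no analogue is known for general elliptic systems. We prove that these bounds persist without it. For every smooth quasilinear system, variational or not, whose linearization is close enough to an isotropic one, the free boundary near points of bounded order of contact is $(n-2)$-rectifiable and has finite Minkowski content. As a consequence, in Signorini's problem of finite elasticity under small loads, the edge of the contact region is rectifiable and has finite measure.
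\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the free boundary in the boundary obstacle problem for quasilinear elliptic systems:
\begin{subequations}\label{Prob}
\begin{align}
\diver \cA(x,Du)&=0&&\text{in }B_1^+,\\
-\cA(x,Du)\,e_n&=\mu\, e_m&&\text{on }B_1',\\
w:=u^m-\psi\ge0,\qquad \mu\ge0,\qquad w\,\mu&=0&&\text{on }B_1'.
\end{align}
\end{subequations}
Here $n\ge3$, the sets $B_r^+$ and $B_r'$ are the intersections of the ball $B_r\subset\R^n$ with $\{x_n>0\}$ and $\{x_n=0\}$, and
\begin{itemize}
\item $u\in C^{1,\alpha}(\overline{B_1^+};\R^m)$ is a weak solution, with $0<\alpha<\frac12$; we call $w$ the \emph{gap} and $\mu$ the \emph{pressure};
\item the obstacle $\psi$ and the matrix valued map $\cA(x,P)$ are smooth, and $\cA$ need not come from an energy;
\item the linearization at $x$ is the tensor $\A_x:=\partial_P\cA(x,Du(x))$.
\end{itemize}
The free boundary, that is the relative boundary of $\{w=0\}$ in $B_1'$, is contained in
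\[
Z:=\{x\in B_1':\ w(x)=\mu(x)=0\}.
\]

A constant tensor $\A$ is \emph{coercive} if $\int_{\R^n_+}\A D\varphi:D\varphi\ge c\int_{\R^n_+}|D\varphi|^2$ for some $c>0$ and all $\varphi\in C_c^\infty(\R^n;\R^m)$. In this case, given $q\in C_c^\infty(\R^{n-1})$, the problem
\begin{equation}\label{Neu}
\diver(\A Dv)=0\ \text{ in }\R^n_+,\qquad -(\A Dv)\,e_n=q\,e_m\ \text{ on }\R^{n-1}
\end{equation}
has a unique finite energy solution. The trace of $v^m$ has Fourier transform $\gamma_\A\hat q$, where the \emph{compliance} $\gamma_\A(\xi)$ is homogeneous of degree $-1$ and smooth in $\A$ and $\xi\neq0$. We call the compliance \emph{isotropic} if $\gamma_\A(\xi)=|T\xi|^{-1}$ for an invertible matrix $T$. This holds for every scalar symmetric operator and, by rotation invariance, for the Lam\'e system. It is in general lost under small perturbations.

\subsection{Previous results}
The problem goes back to Signorini \cite{Sig}, who posed it for an elastic body resting on a rigid support. Fichera \cite{Fic} proved existence in linearized elasticity.

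For the Laplacian the theory is well developed. Solutions are $C^{1,1/2}$ \cite{AC}, and the free boundary is smooth near its regular points (see \cite{ACS,PSU}). Focardi and Spadaro \cite{FS18} proved that the whole free boundary is $(n-2)$-rectifiable and has locally finite Minkowski content. Finer expansions are due to Franceschini and Serra \cite{FSe}.

For nonlinear scalar equations, Di Fazio and Spadaro \cite{DS} established $C^{1,\alpha}$ regularity. Abbatiello, Andreucci and Spadaro \cite{AAS} reached the optimal exponent for energies of the form $\int h(|\nabla u|)$, and pointed out how little is known about the free boundary in the nonlinear case. The theorem of \cite{FS18} has been extended to minimal surfaces \cite{FS20} and to energies whose linearization has Lipschitz coefficients \cite{AFS}. Ferreri, Spolaor and Velichkov \cite{FSV} bounded the dimension of the free boundary for functionals with cubic terms. All these estimates on the free boundary come from a frequency function that is monotone up to summable errors.

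For systems, the first regularity results are due to Kinderlehrer \cite{Kin}. Andersson \cite{And} proved optimal regularity for the linear isotropic Lam\'e system, and R\"uland and Shi \cite{RS2} reduced that problem to the one for the Laplacian. The reduction is not available for anisotropic materials. Nor is it available for isotropic materials in finite elasticity, because the body is in general stretched along the contact surface and $\A_x$ is then anisotropic. The blowups themselves thus solve a problem with no known monotonicity formula. In the related setting of anisotropic nonlocal operators, the methods of Caffarelli, Ros-Oton and Serra \cite{CRS} dispense with such a formula, but they describe the regular points. We are not aware of any earlier bound on the size of the whole free boundary in finite elasticity.

\subsection{Main result: finite measure of the free boundary}
We show that the theorem of \cite{FS18} is stable under arbitrary small perturbations of the operator.

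\begin{theorem}\label{t.main}
Let $\A$ be a coercive tensor with isotropic compliance, let $N\ge2$ be an even integer, and let $M\ge1$. There are $\delta,C>0$, depending only on $n,m,\alpha,\A,N,M$, with the following property. Let $u$ solve \eqref{Prob}, with
\[
\|u\|_{C^{1,\alpha}(B_1^+)}+\|\psi\|_{C^{N+5}(B_1')}+\|\cA\|_{C^{N+5}(B_1^+\times\{|P|\le2M\})}\le M .
\]
Assume that for some $x_0\in B_{1/2}'$ and $r_0\in(0,\delta]$
\begin{equation}\label{hyp}
|\A_{x_0}-\A|\le\delta\qquad\text{and}\qquad \sup_{B'_{r_0}(x_0)}(w+r_0\mu)\ge r_0^N .
\end{equation}
Then $Z\cap B'_{r_0}(x_0)$ is countably $(n-2)$-rectifiable and, for every $s\in(0,r_0]$, it can be covered by $C(r_0/s)^{n-2}$ balls of radius $s$.
\end{theorem}

The second condition in \eqref{hyp} holds for arbitrarily small $r_0$ if the order of contact at $x_0$ is less than $N$. Some such condition is needed, because smooth obstacles can produce free boundaries of positive measure even for the Laplacian \cite{FR}. For scalar variational problems the first condition holds with $\A=\A_{x_0}$, so the theorem applies near every point of finite order, for every smooth elliptic energy. It also covers weakly anisotropic materials and slightly oblique conormal conditions.

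Our main application is to Signorini's problem without linearization. Let $W$ be a stored energy, smooth near the identity matrix $\mathrm{Id}$, with $DW(\mathrm{Id})=0$ and
\[
D^2W(\mathrm{Id})P=\mathsf a\,(P+P^T)+\mathsf b\,(\operatorname{tr}P)\,\mathrm{Id},\qquad \mathsf a>0,\quad 2\mathsf a+n\mathsf b>0 .
\]
Let $\psi$ be real analytic on the torus $\mathbb T^{n-1}$ and let $g\in C^2(\mathbb T^{n-1};\R^n)$. The body
\[
\Omega_\varepsilon=\{x'\in\mathbb T^{n-1},\ -\varepsilon\psi(x')<x_n<1\}
\]
is pressed against the rigid plane $\{x_n=0\}$. The admissible deformations are the maps $y=x+\varepsilon u$ with $u=g$ on the upper face and $y^n\ge0$ on the lower face. An \emph{equilibrium} is a solution of the corresponding variational inequality for $\int_{\Omega_\varepsilon}W(Dy)$. We denote by $w_0,\mu_0$ the gap and the pressure in the linearized problem, which corresponds to $\varepsilon=0$.

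\begin{theorem}\label{t.el}
There is $M_0$ such that, for small $\varepsilon$, there is exactly one equilibrium with $\|u\|_{C^{1,\alpha}}\le M_0$. Assume that $w_0$ and $\mu_0$ do not both vanish identically. Then there are $\varepsilon_0,C>0$ such that, for every $\varepsilon\le\varepsilon_0$, the free boundary of this equilibrium is countably $(n-2)$-rectifiable and its $\cH^{n-2}$ measure is at most $C$.
\end{theorem}

In three dimensions, the edge of the contact region thus has finite length. Both theorems are perturbative: $\delta$ is obtained by compactness and depends on $N$. We prove nothing about strongly anisotropic materials.

\medskip
The proof has three parts. In Section \ref{s2} we obtain a doubling estimate by a growth lemma in the spirit of \cite{SW,AAS}, and we define an approximate frequency. This frequency may increase by a small amount at every scale. The errors are not summable, so it does not control the Jones numbers as it does in \cite{FS18}.

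In Section \ref{s3} we use translation invariance instead. Near a two-dimensional profile we blow up the derivatives of $w$ and $\mu$ along the spine, and find that at each scale one of three things happens. These derivatives decay, or they start to grow and keep growing, or there is a hole in the set of points where they have not started to grow.

In Section \ref{s4} we show that the free boundary can turn only by paying many holes, and that its frequency rises too slowly to affect the count. No Reifenberg theorem is needed.

Several ideas have earlier sources. Linearization around two-dimensional profiles is used in \cite{And,FSe}. The alternative between decay and a hole is modelled on Simon \cite{Sim}. Cone splitting and induction on the frequency come from Cheeger--Naber and Naber--Valtorta \cite{CN,NV}. Lin and Shen \cite{LS} control the turning of approximate tangent planes, in the absence of exact monotonicity, for critical sets in homogenization.

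\section{Frequency function}\label{s2}
Set $d=n-1$, $k=n-2$ and $\kappa=N-\frac12$, and identify $\{x_n=0\}$ with $\R^d$. Until the end of Section \ref{s4} we work under the hypotheses of Theorem \ref{t.main}, with $\delta$ small, and we write $Z_0=Z\cap B'_{r_0}(x_0)$. The second condition in \eqref{hyp} will be used only up to a constant factor. After a linear change of the variables $x'$ we may therefore assume $\gamma_\A(\xi)=|\xi|^{-1}$.

\subsection{The linear problem}
By a \emph{Signorini solution} we mean a function $h\in C^1(\overline{\R^n_+})$, harmonic in $\R^n_+$, with $h\ge0$, $\partial_nh\le0$ and $h\,\partial_nh=0$ on $\R^d$. Its \emph{Cauchy data} are $(h,-\partial_nh)|_{\R^d}$. A harmonic function is determined by its Cauchy data on any open subset of $\R^d$. For $h\neq0$ and $z\in\R^d$, Almgren's frequency is
\[
I_h(z,t)=\frac{t\int_{B_t^+(z)}|\nabla h|^2}{\int_{(\partial B_t(z))^+}h^2}
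=\frac t2\,\frac{d}{dt}\log\fint_{(\partial B_t(z))^+}h^2 .
\]
We use the following facts. For (S1) and (S2) see \cite{AC,ACS,PSU}; (S3) is \cite[Theorem 1]{RS1}.
\begin{itemize}
\item[(S1)] Solutions satisfy local $C^{1,1/2}$ estimates in terms of their $L^2$ norm. The function $I_h(z,\cdot)$ is nondecreasing. If it equals $\lambda$ on an interval, then $h$ is $\lambda$-homogeneous about $z$. If $h(z)=|\nabla h(z)|=0$, then $I_h(z,\cdot)\ge\frac32$.
\item[(S2)] Up to positive factors and the reflection of $x_1$, the homogeneous solutions of degree $\lambda>1$ that depend only on $(x_1,x_n)$ are $\operatorname{Re}(x_1+ix_n)^\lambda$ for $\lambda=2j-\frac12$ or $\lambda=2j$, and $-\operatorname{Im}(x_1+ix_n)^\lambda$ for $\lambda=2j+1$, where $j\ge1$. Their Cauchy data vanish together only on the \emph{spine} $\{x_1=x_n=0\}$.
\item[(S3)] If $h\in H^1(B_2^+)$ is harmonic and satisfies $h\ge\varphi$, $\partial_nh\le0$, $(h-\varphi)\partial_nh=0$ weakly on $B_2'$, then
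$\|h\|_{C^{1,\alpha}(B_1^+)}\le C\big(\|h\|_{L^2(B_2^+)}+\|\varphi\|_{C^{1,\alpha}(B_2')}\big)$.
\item[(S4)] No nonzero Signorini solution is homogeneous of degree $\kappa+1=N+\frac12$.
\end{itemize}
Fact (S4) is due to Franceschini and Savin \cite{FSa}, and the proof is short. The function $Q=\int_{S^{d-1}}\operatorname{Re}(x_n+ix'\cdot e)^{\kappa+1}de$ is harmonic and has degree $\kappa+1$. Both $Q$ and $\partial_nQ$ have the strict sign $(-1)^{N/2}$ on $\R^d\setminus\{0\}$. If $h$ has the same degree, Green's formula gives $\int_{B_1'}(h\,\partial_nQ-Q\,\partial_nh)=0$, so the Cauchy data of $h$ vanish.

By (S1), compactness and uniqueness for the Cauchy problem, if $h(0)=0$ and $I_h(0,\infty)<\infty$, then
\begin{equation}\label{equiv}
\sup_{B_t'}|\nabla h|\simeq \frac1t\Big(\fint_{(\partial B_t)^+}h^2\Big)^{1/2}\qquad\text{for all }t>0,
\end{equation}
with constants depending only on $n$ and on an upper bound for $I_h(0,\infty)$. We write $\cS_*q$ for the single layer potential, which is harmonic in $\R^n_+$ and satisfies $-\partial_n\cS_*q=q$. Its trace $K_*q$ is given by the multiplier $|\xi|^{-1}$.

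\subsection{Schauder estimates}
At every $y\in Z_0$ we have $w(y)=|\nabla w(y)|=\mu(y)=0$ and $|\A_y-\A|\le C\delta^\alpha$. In particular $\A_y$ is uniformly coercive. Let $K_y$ be the operator with multiplier $\gamma_{\A_y}$. Its kernel is homogeneous of degree $1-d$ and smooth off the origin. As $\delta\to0$ the multipliers converge to $|\xi|^{-1}$ in $C^\infty(S^{d-1})$. Hence $K_y\to K_*$ as operators from compactly supported $C^\alpha$ functions to $C^{1,\alpha}_\loc$, and from compactly supported $H^a$ distributions to $H^{a+1}_\loc$.

Fix a smooth cutoff $\chi$, equal to $1$ on $B_1$ and supported in $B_2$, and let $\chi_\rho=\chi(\cdot/\rho)$. Define
\[
\fm(y,r)=r^\alpha\big([\nabla w]_{\alpha,B_r'(y)}+[\mu]_{\alpha,B_r'(y)}\big),\qquad
\fm^*(y,r)=\max\Big\{r^\kappa,\ \sup_{r\le\rho\le4R}\Big(\frac r\rho\Big)^\kappa\fm(y,\rho)\Big\},
\]
where $[\,\cdot\,]_\alpha$ is the H\"older seminorm and $R$ is a small constant fixed in the next proof. The first lemma freezes the coefficients, with an error that is small compared with the gap and the pressure rather than with $u$.

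\begin{lemma}\label{l.freeze}
Let $y\in Z_0$, $L\ge1$ and $2Lr\le R$. Then on $B'_{Lr}(y)$
\[
w=K_y\big(\chi_R(\cdot-y)\,\mu\big)+P+\phi,\qquad
\big\|r^{-1}\phi(y+r\,\cdot)\big\|_{C^{1,\alpha}(B_L')}\le C_L\,r^\alpha\,\fm^*(y,r),
\]
where $P$ is a polynomial of degree at most $N+1$.
\end{lemma}

\begin{proof}
Take $y=0$, drop it from $\fm$, and write $\|v\|_{j,\rho}=\|\rho^{-1}v(\rho\,\cdot)\|_{C^{j,\alpha}(B_1^+)}$. Let $\cS q$ be the solution of \eqref{Neu} for the tensor $\A_0$. For a compactly supported matrix field $F$, let $\mathcal TF$ be the finite energy solution of $\int_{\R^n_+}(\A_0Dv-F):D\varphi=0$ for all $\varphi\in C_c^\infty(\R^n;\R^m)$. By the Schauder estimates \cite{ADN}, both operators map $C^\alpha$ data supported in $B_4$ boundedly into $C^{1,\alpha}(B_4^+)$.

Set $G(x,P)=\cA(x,P)-\A_0P$, so that $\partial_PG(0,Du(0))=0$. For $\rho\le R$ consider the equation
\[
V^\rho=\cS(\chi_\rho\mu)+\mathcal T\big[\chi_{2\rho}\big(G(x,Du-DV^\rho)-G(x,Du)\big)\big].
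\]
In the norm $\|\cdot\|_{1,4\rho}$ the first term is at most $C\fm(2\rho)\le C\rho^\alpha$. On a ball of radius comparable to $\rho^\alpha$, the second term is a Lipschitz function of $V^\rho$ with constant $C\rho^\alpha$. If $R$ is small, the contraction principle gives a solution, and $e^\rho:=V^\rho-\cS(\chi_\rho\mu)$ satisfies
\[
\|e^\rho\|_{1,4\rho}\le C\rho^\alpha\fm(2\rho).
\]
The function $U^\rho=u-V^\rho$ solves the first two equations of \eqref{Prob} in $B_{2\rho}^+$ with pressure $(1-\chi_\rho)\mu$, which vanishes on $B_\rho'$. Higher regularity for the conormal problem gives
\[
\|U^\rho-u(0)-Du(0)x\|_{N+2,\,3\rho/4}\le C\rho^\alpha .
\]

For $2\rho\le R$, the difference $V^{2\rho}-V^\rho=U^\rho-U^{2\rho}$ therefore solves a linear system in $B^+_{3\rho/4}$ with zero conormal derivative. After rescaling, its coefficients differ from $\A_0$ by $O(\rho^\alpha)$ in $C^{N+1,\alpha}$. Hence $\|V^{2\rho}-V^\rho\|_{N+2,\,2\rho/3}\le C\fm(4\rho)$. The function $\cS((\chi_{2\rho}-\chi_\rho)\mu)$ solves the same problem with coefficients $\A_0$. Subtracting, and using the Schauder estimates once more, we get
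\[
\|e^{2\rho}-e^\rho\|_{N+2,\,\rho/2}\le C\rho^\alpha\fm(4\rho).
\]

Let $\rho_j=2^{-j}R$, choose $J$ with $2Lr\le\rho_J<4Lr$, and write
\[
u=\cS(\chi_R\mu)+U^R+e^{\rho_J}+\sum_{j=1}^J(e^{2\rho_j}-e^{\rho_j}).
\]
Take the $m$-th component on $\R^d$ and subtract $\psi$. Let $P$ be the Taylor polynomial of degree $N+1$ of the terms coming from $U^R$, from $\psi$ and from the sum. The rescaled norm of the remainder is at most
\[
C_L\Big(r^{N+1}+\rho_J^\alpha\fm(2\rho_J)+\sum_{j=1}^J\rho_j^\alpha\,\fm(4\rho_j)\Big(\frac r{\rho_j}\Big)^{N+1}\Big)\le C_L\,r^\alpha\fm^*(r),
\]
because $\kappa+\alpha<N+1$.
\end{proof}

The next lemma takes care of the tails. It will be applied both to $(w,\mu)$ and to their derivatives.

\begin{lemma}\label{l.tail}
Let $K_j$ be operators as above, corresponding to $\delta_j\to0$. Let $q_j$ be compactly supported, with $\|q_j(t\,\cdot)\|_{H^{-1}(B_1')}\le Ct^N$ for all $t\ge1$, and let $v_j$ be bounded in $L^2_\loc(\R^d)$. Assume that for each $L\ge1$ and large $j$ we have $v_j=K_jq_j+P_j+\phi_j$ on $B_L'$, where $\deg P_j\le N+1$ and $\phi_j\to0$ in $C^{1,\alpha}(B_L')$. Then
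\begin{equation}\label{local}
v_j=K_j(\chi_{2L}q_j)+f_j+\phi_j\quad\text{on }B_L',\qquad f_j\text{ bounded in }C^2(B_L').
\end{equation}
Moreover, every distributional limit $(v,q)$ of $(v_j,q_j)$ is the Cauchy data of a harmonic function in $\R^n_+$ with polynomial growth. On $B_L^+$ this function differs from $\cS_*(\chi_{2L}q)$ by a smooth one.
\end{lemma}

\begin{proof}
Split $(1-\chi_{2L})q_j$ into dyadic pieces. The potential of the piece at distance $t$ has derivatives of order $N+2$ bounded by $C/t$ on $B_L'$. After we subtract from each potential its Taylor polynomial of degree $N+1$, the series converges in $C^2(B_L')$, uniformly in $j$. The polynomial left over is bounded, because all the other terms are bounded in $L^2(B_L')$. This proves \eqref{local}.

Now form the same series with $q$ and $\cS_*$, starting from $L=1$. The subtracted polynomials are harmonic and even in $x_n$. The sum is thus harmonic in $\R^n_+$, has polynomial growth and has Neumann data $q$. Passing to the limit term by term, we see that its trace differs from $v$ by a polynomial on every ball, hence on $\R^d$. It remains to add the even harmonic extension of this polynomial.
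\end{proof}

\subsection{Doubling}
A \emph{blowup sequence} consists of solutions satisfying the hypotheses of Theorem \ref{t.main} with $\delta=\delta_j\to0$, of points $y_j\in Z_0$, and of radii $r_j\to0$. We do not display the dependence of $w,\mu,r_0,Z_0$ on $j$, and we pass to subsequences without comment.

\begin{lemma}\label{l.comp}
Along a blowup sequence, the pairs
\[
(v_j,q_j)=\frac{1}{\fm^*(y_j,r_j)}\Big(\frac{w(y_j+r_j\,\cdot)}{r_j},\ \mu(y_j+r_j\,\cdot)\Big)
\]
converge in $C^1_\loc\times C^0_\loc$ to the Cauchy data of a Signorini solution $h$ with $h(0)=|\nabla h(0)|=0$. Either $h=0$ or $I_h(0,\infty)\le\kappa+1$. If $\liminf_j\fm(y_j,r_j)/\fm^*(y_j,r_j)>0$, then $h\ne0$.
\end{lemma}

\begin{proof}
The pairs are bounded in $C^{1,\alpha}_\loc\times C^\alpha_\loc$, and $|\nabla v_j|+q_j\le Ct^\kappa$ on $B_t'$ for $1\le t\le4R/r_j$. By Lemma \ref{l.freeze}, Lemma \ref{l.tail} applies to $v_j$ and $\chi_{R/r_j}q_j$. The limit is therefore the Cauchy data of a harmonic function $h$, and the sign and complementarity conditions pass to the limit. If $h\neq0$, its frequency is bounded because $h$ has polynomial growth, and \eqref{equiv} gives $I_h(0,\infty)\le\kappa+1$.

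Suppose that $h=0$, and let $h_j=\cS_*(\chi_4q_j)$, which tends to zero uniformly. By \eqref{local}, on $B_2'$ we have $v_j=h_j-\varphi_j$, where
\[
-\varphi_j=(K_j-K_*)(\chi_4q_j)+f_j+\phi_j .
\]
The functions $f_j$ tend to zero uniformly and are bounded in $C^2$, so $\varphi_j\to0$ in $C^{1,\alpha}(B_2')$. By (S3), $h_j\to0$ in $C^{1,\alpha}(B_1^+)$. Hence $(v_j,q_j)\to0$ in $C^{1,\alpha}\times C^\alpha(B_1')$, which means that $\fm(y_j,r_j)/\fm^*(y_j,r_j)\to0$.
\end{proof}

Set $\fn(y,r)=\sup_{B_r'(y)}(|\nabla w|+\mu)$, and note that $\fn\le C\fm\le C\fm^*$.

\begin{proposition}\label{p.doub}
If $\delta$ is small, then $\fn(y,r)\ge c\,\fm^*(y,r)$ for all $y\in Z_0$ and $r\le r_0$. In particular
\begin{equation}\label{doub}
\fn(y,tr)\le Ct^\kappa\,\fn(y,r)\qquad\text{for }r\le r_0\text{ and }1\le t\le4R/r .
\end{equation}
\end{proposition}

\begin{proof}
Fix $y$ and let $\Theta(r)=r^{-\kappa}\fm^*(y,r)$, which is nonincreasing in $r$. Call a radius $r$ \emph{maximal} if $\fm(y,r)\ge\frac12\fm^*(y,r)$. By \eqref{hyp}, $\fm(y,2r_0)\ge cr_0^{N-1}$, and so $\Theta(2r_0)\ge cr_0^{-1/2}$. Since $\fm\le C$, there is a maximal radius $\rho_0\in[2r_0,Cr_0^{1/(2\kappa)}]$.

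We claim that there is $t_0>0$ such that, for small $\delta$, every maximal $r\le\rho_0$ satisfies $\Theta(t_0r)\ge4\Theta(r)$. Otherwise there is a blowup sequence of maximal radii with $\Theta(r_j/j)<4\Theta(r_j)$. Its limit $h$ is nonzero by Lemma \ref{l.comp}, and $\sup_{B_t'}|\nabla h|\le Ct^\kappa$ for all $t>0$. By \eqref{equiv}, $I_h(0,\cdot)\equiv\kappa+1$, which contradicts (S4).

By the claim, for every maximal $r\le\rho_0$ there is $r'\in[t_0r,r]$ with
\[
(r')^{-\kappa}\fm(y,r')\ge\tfrac12\Theta(t_0r)\ge2\Theta(r).
\]
This radius is maximal, and $r'\le2^{-1/\kappa}r$ because $\fm(y,\cdot)$ is nondecreasing. Iterating, we find a maximal radius in $[t_0r,r]$ for every $r\le\rho_0$. Hence $\fm(y,r)\ge\frac12t_0^\kappa\fm^*(y,r)$ for all $r\le\rho_0$. By Lemma \ref{l.comp}, every blowup sequence with $r_j\le r_0$ then has a nonzero limit, whose Cauchy data cannot vanish on $B_1'$. This gives $\fn\ge c\,\fm^*$.
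\end{proof}

\subsection{The approximate frequency}
For $y\in Z_0$ and $r\le r_0$ let
\[
w_{y,r}=\frac{w(y+r\,\cdot)}{r\,\fn(y,r)},\qquad \mu_{y,r}=\frac{\mu(y+r\,\cdot)}{\fn(y,r)} .
\]
Let $\mathcal F$ be the set of Signorini solutions $h$ with
\[
h(0)=|\nabla h(0)|=0,\qquad I_h(0,\infty)\le\kappa+1,\qquad \sup_{B_1'}(|\nabla_{x'}h|+|\partial_nh|)=1 .
\]
It is compact in $C^1_\loc$ by (S1) and \eqref{equiv}, and we identify its elements with their Cauchy data. We measure distances between pairs in a fixed metric inducing the topology of $C^1_\loc\times C^0_\loc$; for this purpose $w_{y,r}$ and $\mu_{y,r}$ are multiplied by $\chi_{R/r}$. Choose $h\in\mathcal F$ nearest to $(w_{y,r},\mu_{y,r})$ and define
\[
I(y,r):=I_h(0,1)\in[\tfrac32,\kappa+1].
\]

From now on, blowup sequences have $r_j\le\delta_jr_0$ and are normalized by $\fn$, so that their limits $h$ belong to $\mathcal F$. If $y_j'\in Z_0$ and $(y_j'-y_j)/r_j\to z$, then $h(z)=|\nabla h(z)|=0$. Moreover, for each $t>0$ the pairs at $(y_j',tr_j)$ converge to a multiple of $h(z+t\,\cdot)$, and
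\begin{equation}\label{conv}
I(y_j',tr_j)\to I_h(z,t).
\end{equation}
In particular, for each fixed $t\in(0,1)$,
\begin{equation}\label{mono}
I(y,tr)\le I(y,r)+o(1)\qquad\text{as }\delta\to0,
\end{equation}
uniformly in the solution, in $y\in Z_0$ and in $r\le\delta r_0$.

For $\lambda\in\R$, let $\cP_\lambda$ be the set of $\lambda$-homogeneous elements of $\mathcal F$ that are invariant along a $k$-dimensional subspace of $\R^d$. By (S2), it is either empty or consists of the rotations of one function. We say that $y$ is \emph{$\epsilon$-flat at scale $r$} if $(w_{y,r},\mu_{y,r})$ is within distance $\epsilon$ of $\cP_\lambda$. The value of $\lambda$ will be clear from the context.

\begin{lemma}\label{l.split}
Given $\lambda$ and $\epsilon,\vartheta\in(0,1)$, there is $\sigma>0$ such that the following holds if $\delta\le\sigma$. If $y\in Z_0$ is not $\epsilon$-flat at a scale $r\le\delta r_0$, then the set
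\[
\{y'\in Z_0:\ |y'-y|\le2r,\quad I(y',r)\le\lambda+2\sigma,\quad I(y',\vartheta r)>\lambda-\sigma\}
\]
lies within distance $\vartheta r$ of an affine plane of dimension $k-1$.
\end{lemma}

\begin{proof}
Otherwise, letting $\sigma\to0$ and using \eqref{conv}, we obtain a limit $h$ and $k+1$ affinely independent points $z_i$ with $I_h(z_i,\cdot)\equiv\lambda$ on $[\vartheta,1]$. Then $(x-z_i)\cdot\nabla h=\lambda h$ for each $i$. So $h$ is invariant along the plane through the points $z_i$, and is one of the solutions in (S2). Its spine contains $0$, because $h(0)=|\nabla h(0)|=0$. Thus $h\in\cP_\lambda$, a contradiction.
\end{proof}

\section{Blowup sequences at flat points}\label{s3}
In this section $\lambda$ is fixed, with $\cP_\lambda\neq\emptyset$, and $\theta=\alpha^2/4$. For $\tau\in\R^d$, $y\in Z_0$ and $r\le r_0$ let
\[
D_\tau(y,r)=\|\partial_\tau w_{y,r}\|_{L^2(B_1')}+\|\partial_\tau\mu_{y,r}\|_{H^{-1}(B_1')}\le C|\tau| .
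\]
For $r\le\delta r_0$ we define the \emph{excess}
\[
E(y,r)=\min_{\nu\in S^{d-1}}\ \max\Big\{\Big(\frac r{r_0}\Big)^\theta,\ \sup_{1\le t\le r_0/r}\ \max_{\tau\perp\nu,\ |\tau|=1}t^{-\theta}D_\tau(y,tr)\Big\},
\]
and we let $\nu(y,r)$ be a minimizer.

No element of $\mathcal F$ has constant Cauchy data on $B_1'$, so $\max_{|\tau|=1}D_\tau(y,r)\ge c$ for small $\delta$. Every unit vector is the sum of vectors in $\nu^\perp$ and $\nu'^\perp$ of length at most $C/|\nu\wedge\nu'|$. Therefore
\begin{equation}\label{tilt}
D_\tau(y,r)\le a\ \text{ for all unit }\tau\in\nu^\perp\cup\nu'^\perp\quad\Longrightarrow\quad|\nu\wedge\nu'|\le Ca .
\end{equation}
We denote by $\omega$ any quantity that tends to zero with $\epsilon+\delta$. By compactness and (S2), if $y$ is $\epsilon$-flat at scale $r$ and $y'\in Z_0$ satisfies $|y'-y|\le4r$, then
\begin{equation}\label{flat}
E(y,r)+|I(y,r)-\lambda|+\frac{|(y'-y)\cdot\nu(y,r)|}r+|\nu(y',r)\wedge\nu(y,r)|\le\omega .
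\end{equation}

\subsection{The linearized problem}
Let $p\in\cP_\lambda$ have spine $\Pi=\{x_1=x_n=0\}$. Consider the harmonic functions $v\in H^1_\loc(\overline{\R^n_+})$ such that, on $\R^d$,
\begin{equation}\label{lin}
\partial_nv=0\ \text{ where }p>0,\qquad v=0\ \text{ where }\partial_np<0 .
\end{equation}
Since $\Pi$ has zero capacity, these are the weak solutions of a Neumann, Dirichlet or mixed problem. By separation of variables, each solution of polynomial growth is a finite sum of homogeneous ones, of nonnegative degrees.

These degrees lie in $\lambda+\mathbb Z$. Indeed, a derivative along $\Pi$ is again a solution and has degree one less. Repeated differentiation therefore ends with a nonzero solution that depends only on $(x_1,x_n)$, and such solutions are explicit.

Let $\cV$ be the span of the homogeneous solutions of degree at most $\lambda-1$. It is finite dimensional and invariant under translations along $\Pi$. Its only elements of degree $\lambda-1$ that are invariant along $\Pi$ are the multiples of $\partial_1p$.

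\begin{lemma}\label{l.lin}
Let a blowup sequence converge to $p$. Set $E_j=E(y_j,r_j)$ and $\nu_j=\nu(y_j,r_j)$, and let $\tau_j\perp\nu_j$ be unit vectors. Then
\[
(v_j,q_j)=E_j^{-1}\big(\partial_{\tau_j}w_{y_j,r_j},\ \partial_{\tau_j}(\chi_{R/r_j}\mu_{y_j,r_j})\big)
\]
converges strongly in $L^2_\loc\times H^{-1}_\loc$ to the Cauchy data of some $v\in\cV$.
\end{lemma}

\begin{proof}
By the definition of the excess, for $1\le t\le r_0/r_j$ we have
\begin{equation}\label{growth}
\|v_j(t\,\cdot)\|_{L^2(B_1')}+t\,\|q_j(t\,\cdot)\|_{H^{-1}(B_1')}\le t^\theta\,\frac{\fn(y_j,tr_j)}{\fn(y_j,r_j)}\le Ct^{\kappa+\theta}.
\end{equation}
For $t>r_0/r_j$ we have $E_j\ge t^{-\theta}$, so the bound $Ct^{\kappa+\theta}$ for the term with $q_j$ follows from \eqref{doub} alone.

Let $(\tilde v_j,\tilde q_j)$ be defined like $(v_j,q_j)$, with $\partial_{\tau_j}$ replaced by the difference quotient of step $b_j=r_j^{\alpha/2}$. These are averages of translates of $(v_j,q_j)$, so they obey the same bounds. Since $w_{y_j,r_j}$ and $\mu_{y_j,r_j}$ are bounded in $C^{1,\alpha}_\loc$ and $C^\alpha_\loc$, and $E_j\ge r_j^\theta$, the two pairs differ by $O(b_j^\alpha/E_j)=o(1)$ in $L^2_\loc\times H^{-1}_\loc$.

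Take difference quotients in Lemma \ref{l.freeze}. They commute with $K_{y_j}$, and the new remainder is $O(r_j^\alpha/(b_jE_j))=o(1)$ in $C^{1,\alpha}_\loc$. So Lemma \ref{l.tail} applies to $(\tilde v_j,\tilde q_j)$. In addition, the sign and complementarity conditions give $\tilde v_j\tilde q_j\le0$ on every fixed ball, for large $j$. For $\zeta\in C_c^\infty(B_L')$, formula \eqref{local} now yields
\[
0\ge\int\zeta^2\tilde q_j\tilde v_j=\int\zeta\tilde q_j\,K_j(\zeta\tilde q_j)+\int\zeta\tilde q_j\,\Big([\zeta,K_j](\chi_{2L}\tilde q_j)+\zeta(f_j+\phi_j)\Big).
\]
The first integral on the right is at least $c\|\zeta\tilde q_j\|^2_{H^{-1/2}}$, because the multiplier has real part at least $c/|\xi|$. The commutator has order $-2$, so the bracket in the second integral is bounded in $H^1_\loc$. Hence $\tilde q_j$ is bounded in $H^{-1/2}_\loc$ and, by \eqref{local}, $\tilde v_j$ is bounded in $H^{1/2}_\loc$. This gives the strong convergence.

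By Lemma \ref{l.tail}, the limit is the Cauchy data of a harmonic function $v\in H^1_\loc(\overline{\R^n_+})$ of polynomial growth. For large $j$, the pressure vanishes on a given compact subset of $\{p>0\}$, and the gap vanishes on a given compact subset of $\{\partial_np<0\}$. So $v$ satisfies \eqref{lin}. Finally, for fixed $t$ the middle term in \eqref{growth} tends to $t^{\lambda-1+\theta}$. As $\theta<1$, no component of $v$ has degree greater than $\lambda-1$.
\end{proof}

\subsection{Decay, instability and holes}
Given constants $\rho\in(0,\frac12)$ and $A\ge2$, we say that a scale $r$ is, for the point $y$,
\begin{itemize}
\item \emph{decaying}, if $E(y,\rho r)\le\frac12E(y,r)$;
\item \emph{unstable}, if $E(y,\rho r)\ge A\,E(y,r)$;
\item \emph{neutral}, otherwise.
\end{itemize}

\begin{proposition}\label{p.hole}
The constants $\rho,A$ and a number $\eta\in(0,1)$ can be chosen so that the following holds whenever $\delta\le\eta$ and $y\in Z_0$ is $\eta$-flat at a scale $r\le\delta r_0$.
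\begin{itemize}
\item[(i)] If $r$ is unstable for $y$, then so is $\rho r$.
\item[(ii)] If $r$ is not decaying for $y$, then there is $z\in y+\nu(y,r)^\perp$ with $|z-y|\le r$ such that every point of $Z_0\cap B'_{\eta r}(z)$ has an unstable scale of the form $\rho^ir\ge\eta r$, with $i\in\{0,1,2,\dots\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider a blowup sequence converging to $p$, with $\nu_j\to e_1$, and apply Lemma \ref{l.lin} to converging orthonormal bases of $\nu_j^\perp$. We obtain a linear map $\Pi\ni\tau\mapsto v_\tau\in\cV$, whose norm is bounded by a fixed constant in view of \eqref{growth}. For $z\in\Pi$ and $t>0$ define the norm
\[
\|v\|_{z,t}=t^{1-\lambda}\Big(\|v(z+t\,\cdot)\|_{L^2(B_1')}+t\,\|(\partial_nv)(z+t\,\cdot)\|_{H^{-1}(B_1')}\Big)
\]
on $\cV$. Write $v_\tau=\sum_{i\ge0}v^{i}_{\tau,z}$, where $v^i_{\tau,z}$ is homogeneous of degree $\lambda-1-i$ about $z$, and set
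\[
\ell_z(t)=\sum_{i\ge1}t^{-i}\max_{|\tau|=1}\|v^i_{\tau,z}\|_{z,1}.
\]
Note that $\ell_z(\rho t)\ge\rho^{-1}\ell_z(t)$.

\smallskip
\textsc{Step 1.} Let $|z|\le1$ and $t\le1$, and let $y_j'\in Z_0$ satisfy $(y_j'-y_j)/r_j\to z$. We show that
\begin{equation}\label{two}
c_1\ell_z(t)\le\liminf_j\frac{E(y_j',tr_j)}{E_j}\le\limsup_j\frac{E(y_j',tr_j)}{E_j}\le C_1(1+\ell_z(t)),
\end{equation}
where $c_1$ and $C_1\ge1$ do not depend on $t$, $z$ or the sequence.

If $b_j\perp\nu_j$ and $b_j\to b$, the plane orthogonal to $\nu_j+E_jb_j$ consists of the vectors $\tau-E_j(b_j\cdot\tau)\nu_j$ with $\tau\perp\nu_j$. By Lemma \ref{l.lin}, for these vectors
\begin{equation}\label{lim}
E_j^{-1}D_{\tau-E_j(b_j\cdot\tau)\nu_j}(y_j',t'r_j)\to\|v_\tau-(b\cdot\tau)\partial_1p\|_{z,t'},\qquad\text{uniformly for }t\le t'\le1 .
\end{equation}
For $1\le t'\le r_0/r_j$ the left-hand side is at most $C(1+|b|)(t')^\theta$. Indeed, if $3t'r_j\le r_0$ we compare with the ball of radius $3t'r_j$ centred at $y_j$ and use \eqref{doub}. Otherwise we use $D_\tau\le C$ and $E_j\ge(r_j/r_0)^\theta$. The choice $b_j=0$ gives the upper bound in \eqref{two}.

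For the lower bound, the upper bound and \eqref{tilt} show that $\nu(y_j',tr_j)$ is parallel to $\nu_j+E_jb_j$ with $b_j$ bounded. We then use \eqref{lim} with $t'=t$. Subtracting a multiple of $\partial_1p$ does not affect the components with $i\ge1$, and all norms on $\cV$ are equivalent. This proves \eqref{two}.

If $v_\tau=(b\cdot\tau)\partial_1p$ for some $b$ and all $\tau$, then $|b|\le C$ and the limit in \eqref{lim} is zero. Increasing $C_1$ if necessary, we get in this case
\begin{equation}\label{pure}
\limsup_j E(y_j,tr_j)/E_j\le C_1t^\theta .
\end{equation}

\smallskip
\textsc{Step 2.} Fix $A=2C_1$, and fix $\rho$ so that $C_1\rho^\theta<\frac12$ and $c_1>2AC_1\rho$. Applying \eqref{two} at $t$ and at $\rho t$, we find
\begin{equation}\label{uns}
\ell_z(t)\ge1\quad\Longrightarrow\quad tr_j\text{ is unstable for }y_j'\text{ when $j$ is large.}
\end{equation}
If (i) or (ii) fails for each $\eta=1/j$, we obtain a blowup sequence as above.

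Suppose that (i) fails. Since $r_j$ is unstable for $y_j$, \eqref{two} gives $\ell_0(\rho)\ge1$. By \eqref{uns}, $\rho r_j$ is unstable for $y_j$, a contradiction.

Suppose that (ii) fails. If $\ell_z\equiv0$ for all $z\in\Pi$ with $|z|<\frac12$, then each $v_\tau$ is $(\lambda-1)$-homogeneous about all these points. It is thus invariant along $\Pi$, and so a multiple of $\partial_1p$. By \eqref{pure}, $r_j$ would be decaying, which it is not. Hence there are $z\in\Pi$ with $|z|<\frac12$ and $i\ge0$ such that $\ell_z(\rho^i)\ge1$. Let $z_j$ be the projection of $y_j+r_jz$ on $y_j+\nu_j^\perp$. Since (ii) fails, for large $j$ there is $y_j'\in Z_0\cap B'_{r_j/j}(z_j)$ for which $\rho^ir_j$ is not unstable. But $(y_j'-y_j)/r_j\to z$, which contradicts \eqref{uns}.
\end{proof}

\section{Proof of the measure estimate}\label{s4}
We prove the two assertions of Theorem \ref{t.main} by the same argument. For $s>0$, let $\Phi_s(S)$ be $s^k$ times the least number of closed balls of radius $s$ that cover $S$, and let $\varkappa=1$. Once we know that $\cH^k(Z_0)<\infty$, we shall also take $s=0$. In that case $\Phi_0(S)=\cH^k(S\cap Z^{\rm u})$, where $Z^{\rm u}$ is the purely unrectifiable part of $Z_0$, and $\varkappa=0$. In both cases $\Phi_s$ is countably subadditive. Define the nondecreasing function
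\[
\cM(\Lambda)=\sup_{x\in\R^d,\ s<r\le\delta r_0}\ r^{-k}\,\Phi_s\big(\{y\in Z_0:\ |y-x|\le r,\ I(y,r)\le\Lambda\}\big).
\]

\begin{proposition}\label{p.step}
For every $\lambda\in\R$ there are $\sigma,C>0$ with the following property. Given $\sigma'\in(0,\sigma]$, if $\delta$ is small enough, independently of $s$, then
\[
\cM(\Lambda)\le\tfrac12\cM(\Lambda+\sigma')+C\cM(\lambda-\sigma)+C\varkappa\qquad\text{for all }\Lambda\in[\lambda+\tfrac\sigma2,\lambda+\sigma].
\]
\end{proposition}

\begin{proof}
If $\cP_\lambda\ne\emptyset$, let $\rho,A,\eta$ be given by Proposition \ref{p.hole}. We shall choose, in this order, a large integer $J$ and small numbers $\epsilon\le\eta$, $\vartheta$, $\sigma$ and $\delta$, with $\sigma$ given by Lemma \ref{l.split}. Only $\delta$ depends on $\sigma'$. We say \emph{flat} for $\epsilon$-flat. Let $S$ be one of the sets in the definition of $\cM(\Lambda)$, and let $r$ be its radius.

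\smallskip
\textsc{Step 1: balls that are not flat.} Let $y\in Z_0$ fail to be flat at a scale $t\in(s,r]$. Let $S'\subset Z_0$ lie within distance $2t$ of $y$, with $I(\cdot,t)\le\Lambda+\sigma'/2$ on $S'$. We claim that
\begin{equation}\label{gain}
\Phi_s(S')\le t^k\big(C\vartheta\,\cM(\Lambda+\sigma')+C_\vartheta\,\cM(\lambda-\sigma)+C_\vartheta\,\varkappa\big),
\end{equation}
with $C$ dimensional. This is trivial if $\vartheta t\le s$. Otherwise, by Lemma \ref{l.split}, the points of $S'$ with $I(\cdot,\vartheta t)>\lambda-\sigma$ are covered by $C\vartheta^{1-k}$ balls of radius $\vartheta t$. By \eqref{mono} they satisfy $I(\cdot,\vartheta t)\le\Lambda+\sigma'$. The other points are covered by $C\vartheta^{-d}$ balls of radius $\vartheta t$. This proves \eqref{gain}.

If some point of $S$ is not flat at scale $r$, then \eqref{gain} with $C\vartheta\le\frac12$ gives the required bound for $\Phi_s(S)$. So we assume that $\cP_\lambda\neq\emptyset$ and that all points of $S$ are flat at scale $r$. By \eqref{flat}, the vectors $\nu(y,r)$ with $y\in S$ are then within $\omega$ of $\pm\nu_0$ for a fixed unit vector $\nu_0$.

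\smallskip
\textsc{Step 2: stopping scales.} In the rest of the proof a \emph{scale} is a number $\rho^ir$ with $i\ge0$. For $y\in S$ let $s_y$ be the largest scale $t$ at which one of the following occurs:
\begin{itemize}
\item[(a)] $t\le s$;
\item[(b)] $y$ is not flat at scale $t$;
\item[(c)] $t$ is the $J$-th neutral scale of $y$.
\end{itemize}
Divide $S$ into $S_a,S_b,S_c$ according to the first item that applies. If none ever does, which requires $s=0$, set $s_y=0$ and put $y$ in $S_a$. Note that $s_y<r$ if $J\ge2$.

Consider the scales $t\ge s_y$ at which $y$ is flat. By Proposition \ref{p.hole}(i), once one of them is unstable, all the smaller ones are. They therefore consist of at most $J$ neutral scales, at most $J+1$ blocks of consecutive decaying scales, and one final block of unstable scales. On each block the excess varies at least geometrically. By \eqref{flat} and \eqref{tilt}, at these scales
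\begin{equation}\label{sum}
\sum_tE(y,t)\le CJ\omega\qquad\text{and}\qquad|\nu(y,t)\wedge\nu_0|\le CJ\omega .
\end{equation}
We take $\epsilon$ and $\delta$ so small that $J\omega$ is small compared with $\rho$ and $\eta$. Let $y,y'\in S$ with $|y'-y|>s_y$. Using \eqref{flat} at the smallest scale $t\ge\min\{|y'-y|,r\}$, we obtain
\begin{equation}\label{cone}
|(y'-y)\cdot\nu_0|\le\tfrac12|y'-y| .
\end{equation}

\smallskip
\textsc{Step 3: the frequency barely rises.} We claim that, if $\delta$ is small, then
\begin{equation}\label{rise}
I(y,t)\le\Lambda+\sigma'/2\qquad\text{for all }y\in S\text{ and all scales }t\ge s_y .
\end{equation}
First, there are $i_0$ and $\epsilon'>0$ such that, for small $\delta$,
\[
t=\rho^ir>s_y,\quad i\ge i_0,\quad E(y,t)\le\epsilon'\qquad\Longrightarrow\qquad I(y,t)\le\lambda+\sigma/2 .
\]
Otherwise we get a limit $h$ with $I_h(0,1)\ge\lambda+\sigma/2$ whose Cauchy data are invariant along a $k$-plane. Then $h$ itself is invariant along that plane. Flatness at the larger scales and \eqref{flat} give $I_h(0,\infty)\le\lambda+\frac14$. A blowdown of $h$ is one of the solutions in (S2), so $I_h(0,\infty)\in\frac12\mathbb Z$. Hence $I_h(0,\infty)\le\lambda$, a contradiction.

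Since $\Lambda\ge\lambda+\sigma/2$, it follows from \eqref{sum} that $I(y,t)>\Lambda$ for at most $i_0+CJ/\epsilon'+1$ scales $t\ge s_y$. This number does not depend on $\delta$. As $I(y,r)\le\Lambda$, the claim follows from \eqref{mono}.

\smallskip
\textsc{Step 4: packing.} In each of the three classes, select greedily points $y_i$ with $s_i:=s_{y_i}>0$, larger scales first, so that $|y_i-y_j|>\max\{s_i,s_j\}$ for $i\ne j$. Every point $y$ of the class with $s_y>0$ can then be assigned to a centre $y_i$ with $s_i\ge s_y$ and $|y-y_i|\le s_i$. By \eqref{rise}, the points assigned to $y_i$ satisfy $I(\cdot,s_i)\le\Lambda+\sigma'/2$.

Let $\pi$ be the orthogonal projection on $\nu_0^\perp\cong\R^k$ and let $x_i=\pi y_i$. By \eqref{cone},
\begin{equation}\label{sep}
|x_i-x_j|\ge\tfrac12|y_i-y_j|\ge\tfrac12\max\{s_i,s_j\}\qquad\text{for }i\ne j .
\end{equation}
The $k$-dimensional balls $Q_i$ with centre $x_i$ and radius $s_i/8$ are thus disjoint, and $\sum_is_i^k\le C_0r^k$ with $C_0$ dimensional.

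If $s>0$, then $\rho s<s_i\le s$ for the class $S_a$, and so $\Phi_s(S_a)\le Cr^k$. If $s=0$, then $S_a$ lies on a Lipschitz graph by \eqref{cone}, and $\Phi_0(S_a)=0$. For $S_b$ we sum \eqref{gain} over the centres and take $\vartheta$ with $CC_0\vartheta\le\frac14$. Altogether,
\begin{equation}\label{ab}
\Phi_s(S_a\cup S_b)\le r^k\big(\tfrac14\cM(\Lambda+\sigma')+C\cM(\lambda-\sigma)+C\varkappa\big).
\end{equation}

\smallskip
\textsc{Step 5: many holes.} Now let $y_i$ be the centres of the class $S_c$, and let $\Omega=\bigcup_iQ_i$. By Step 2, no scale $t\ge s_i$ is unstable for $y_i$. We claim that for each of the $J$ neutral scales $t\ge s_i$ of $y_i$ there is $a\in\R^k$ with
\begin{equation}\label{hole}
|a-x_i|\le3t,\qquad\dist(a,\Omega)\ge\eta t/8 .
\end{equation}

Let $z$ be given by Proposition \ref{p.hole}(ii) for $y_i$ and $t$. Suppose that $|x_j-\pi z|\le\eta t/4$. Then $|y_j-y_i|\le4t$ by \eqref{sep}, and so $|(y_j-z)\cdot\nu(y_i,t)|\le\omega t$ by \eqref{flat}. Together with \eqref{sum} this gives $|y_j-z|<\eta t$. So $y_j$ has an unstable scale not smaller than $\eta t$, and $s_j>\eta t$. It follows that $Q_j$ can come within distance $\eta t/8$ of $\pi z$ only if $s_j\ge\eta t$.

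If no $Q_j$ does, take $a=\pi z$. If some $Q_j$ does, then $s_j\le4t$: this is clear for $j=i$, and for $j\ne i$ it follows from $s_j/2\le|x_i-x_j|\le t+\eta t/8+s_j/8$. In this case take any $a$ with $|a-x_j|=s_j/4$. By \eqref{sep}, $\dist(a,\Omega)\ge s_j/8$. This proves \eqref{hole}.

For a scale $t$, let $\Omega_t$ be the union of the balls $Q_i$ for which $t\ge s_i$ is neutral for $y_i$, and let
\[
F_t=\{a\in\R^k:\ \eta t/16\le\dist(a,\Omega)\le5t\}.
\]
By \eqref{hole}, the ball of radius $5t$ about any point of $\Omega_t$ meets $F_t$ in a set of measure at least $c(\eta t)^k$. By Fubini's theorem, $|\Omega_t|\le C\eta^{-k}|F_t|$. The sets $F_t$ lie in a ball of radius $7r$, and their overlap is bounded in terms of $\rho$ and $\eta$. Therefore
\[
J\,|\Omega|=\sum_t|\Omega_t|\le C(n,\rho,\eta)\,r^k .
\]
We fix $J$ so large that this gives $\sum_is_i^k\le r^k/4$. By Step 4, $\Phi_s(S_c)\le\frac14r^k\cM(\Lambda+\sigma')$. Adding \eqref{ab} completes the proof.
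\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $0<s<\delta r_0$. Then $\cM_\infty:=\cM(N+1)$ is finite and bounds every value of $\cM$, while $\cM(1)=0$. Iterating Proposition \ref{p.step} from $\Lambda=\lambda+\sigma/2$ gives
\begin{equation}\label{iter}
\cM(\lambda+\tfrac\sigma2)\le2^{-\lfloor\sigma/(2\sigma')\rfloor}\cM_\infty+2C\big(\cM(\lambda-\sigma)+\varkappa\big).
\end{equation}
Cover $[1,N+1]$ by finitely many intervals $(\lambda-\sigma/2,\lambda+\sigma/2)$, with $\sigma=\sigma(\lambda)$. Starting from $\cM(1)=0$ and using \eqref{iter} at most once for each interval, we reach
\[
\cM_\infty\le C'\,2^{-c/\sigma'}\cM_\infty+C'\varkappa ,
\]
where $c$ and $C'$ do not depend on $\sigma'$, $\delta$ or $s$. We fix $\sigma'$ so that $C'2^{-c/\sigma'}\le\frac12$, and then we fix $\delta$. Hence $\cM_\infty\le2C'\varkappa$. Covering $B'_{r_0}(x_0)$ by $C\delta^{-d}$ balls of radius $\delta r_0$, we obtain $\Phi_s(Z_0)\le Cr_0^k$. For $s\ge\delta r_0$ this bound is trivial.

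Letting $s\to0$, we also get $\cH^k(Z_0\cap B_r'(x))\le Cr^k$ for all $x$ and $r\le\delta r_0$. So $\Phi_0$ is defined and the corresponding $\cM_\infty$ is finite. The same argument with $\varkappa=0$ gives $\cM_\infty=0$. Thus $\cH^k(Z^{\rm u})=0$, and $Z_0$ is countably $k$-rectifiable.
\end{proof}

\section{Finite elasticity}
\begin{proof}[Proof of Theorem \ref{t.el}]
The tensor $\A=D^2W(\mathrm{Id})$ is coercive by Korn's inequality, and $\gamma_\A$ is a positive multiple of $|\xi|^{-1}$. Multiplying $W$ by a constant, we may assume $\gamma_\A=|\xi|^{-1}$. We regard $u$ as a function on the slab $\mathbb T^{n-1}\times(0,1)$ by means of the map $X(x)=(x',x_n-\varepsilon\psi(x')(1-x_n))$. The equilibria are then the solutions of \eqref{Prob} in the slab, with $m=n$, $u=g$ on the upper face, and
\[
\cA_\varepsilon(x,P)=\varepsilon^{-1}\det DX\ DW\big(\mathrm{Id}+\varepsilon P\,DX^{-1}\big)\,DX^{-T}=:\A P+G_\varepsilon(x,P).
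\]
On bounded sets, $G_\varepsilon=O(\varepsilon)$ in every $C^l$ norm.

\smallskip
\textsc{Step 1: existence.} For $F\in C^\alpha$, let $u_F$ solve the linear variational inequality with stress $\A Du+F$ and the same constraints. By Korn's inequality, $\|u_F-u_{F'}\|_{H^1}\le C\|F-F'\|_{L^2}$. We claim that
\begin{equation}\label{apriori}
\|u_F\|_{C^{1,\alpha}}\le C\big(\|F\|_{C^\alpha}+\|g\|_{C^2}+\|\psi\|_{C^2}\big).
\end{equation}
Away from the lower face this is the Schauder estimate. Near a point of the lower face we reduce to the scalar problem, as in \cite{RS2}. Let $\mu\in H^{-1/2}$ be the pressure, let $\zeta$ be a cutoff equal to $1$ near that point, and let $\cS(\zeta\mu)$ be the corresponding solution of \eqref{Neu}. Near the point, $U=u_F-\cS(\zeta\mu)$ solves the system with zero pressure, so its $C^{1,\alpha}$ norm is bounded by the right-hand side of \eqref{apriori}. On the lower face,
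\begin{equation}\label{red}
u_F^n-\psi=K_*(\zeta\mu)+U^n-\psi .
\end{equation}
Thus $\cS_*(\zeta\mu)$ solves the scalar problem with obstacle $\psi-U^n$. By (S3), $\mu$ is bounded in $C^\alpha$, and \eqref{apriori} follows from the Schauder estimates.

For a suitable $M_0$ and small $\varepsilon$, the map $u\mapsto u_{G_\varepsilon(\cdot,Du)}$ therefore preserves the set $\{\|u\|_{C^{1,\alpha}}\le M_0\}$ and is a contraction in $H^1$. This set is closed in $H^1$, so the map has a unique fixed point $u_\varepsilon$ in it. As $\varepsilon\to0$, $u_\varepsilon$ converges to the linearized solution in $H^1$, hence in $C^1$. In particular the gap $w_\varepsilon$ and the pressure $\mu_\varepsilon$ converge uniformly to $w_0$ and $\mu_0$.

\smallskip
\textsc{Step 2: the linearized solution has finite order.} When $F=0$, the function $U$ in \eqref{red} is real analytic up to the lower face \cite{MN}. Add to $\cS_*(\zeta\mu_0)$ the even harmonic extension of $U^n-\psi$. In a small half ball we obtain a solution of the scalar problem with zero obstacle, whose Cauchy data are $(w_0,\mu_0)$.

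If this solution vanished identically in one such half ball, then uniqueness for the Cauchy problem and the connectedness of the torus would give $w_0\equiv\mu_0\equiv0$, which is excluded. By the monotonicity of its frequency and the local form of \eqref{equiv}, for every $x_0$ there is therefore an even integer $N=N(x_0)\ge2$ such that
\[
\sup_{B_r'(x_0)}(w_0+r\mu_0)\ge2r^{N}\qquad\text{for all small }r .
\]

\smallskip
\textsc{Step 3: conclusion.} For each $x_0$ choose such a radius $r_0\le\delta$, where $\delta$ is given by Theorem \ref{t.main} for $N(x_0)$ and for a bound $M$ that is uniform in $\varepsilon$. Finitely many of the balls $B'_{r_0}(x_0)$ cover the torus. For small $\varepsilon$, both conditions in \eqref{hyp} hold for $u_\varepsilon$ in each of them, by Step 1. Theorem \ref{t.main} shows that $\{w_\varepsilon=\mu_\varepsilon=0\}$, which contains the free boundary, is countably $(n-2)$-rectifiable and has $\cH^{n-2}$ measure bounded independently of $\varepsilon$. The maps $X$ and $x+\varepsilon u_\varepsilon$ are uniformly Lipschitz, so the same holds in the reference and in the deformed configuration.
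\end{proof}

\end{document}
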